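\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amssymb,enumitem}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathcal{C}}
\newcommand\D{\mathcal{D}}
\newcommand\E{\mathcal{E}}
\newcommand\F{\mathcal{F}}
\newcommand\HH{\mathcal{H}}
\newcommand\LL{\mathcal{L}}
\newcommand\M{\mathcal{M}}
\newcommand\NN{\mathcal{N}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\X{\mathcal{X}}
\newcommand\V{\mathbf{V}}
\newcommand\W{\mathbf{W}}
\newcommand\pp{\mathbf{p}}
\newcommand\e{\varepsilon}
\newcommand\pa{\partial}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
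\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Failure of soliton resolution for critical gKdV]{Oscillating bubbles and failure of soliton resolution\\ for the critical gKdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mass critical generalized Korteweg--de Vries equation
$\pa_t u+\pa_x(\pa_{xx}u+u^5)=0$ has solutions which are global and bounded in $H^1$ for large time,
but do not split into solitons and a linear wave, even along a sequence of times.
The simplest one is asymptotic in $H^1$, as $t\to+\infty$, to
\[
\Big(\frac{24}5\Big)^{\frac14}\frac1{\lambda^{\frac12}(t)}\,Q\Big(\frac{x-\sigma(t)}{\lambda(t)}\Big)\cos(x+\gamma(t)),
\qquad \lambda^3(t)=\frac{3\sqrt{17}}{5\pi}\,t,
\]
where $Q$ is the ground state, $\sigma(t)\sim-3t$ and $\gamma(t)\sim t$.
Its mass is $\sqrt{6/5}$ times that of a soliton, and its Fourier transform concentrates at two points.
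Any number of such bubbles can be combined with any number of solitons and with a linear wave taken in a dense class.
The proof rests on an expansion to all orders around the ground state of the quintic Schr\"odinger equation,
and on a nonlocal energy which controls the remainder for all large times.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

This paper concerns the large time behavior of real-valued solutions of
\be\label{kdv}
\mathrm{(gKdV)}\qquad \pa_t u+\pa_x(\pa_{xx}u+u^5)=0,\qquad x\in\R.
\ee
By~\cite{KPV}, each initial datum in $H^1$ generates a solution which can be continued as long as its $H^1$ norm stays bounded,
and which keeps any additional Sobolev regularity.
The mass $\int u^2$ and the energy $E(u)=\frac12\int(\pa_xu)^2-\frac16\int u^6$ do not depend on time.
The set of solutions is preserved by translations, by change of sign, and by the scaling
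\be\label{scaling}
u(t,x)\mapsto\rho^{\frac12}u(\rho^3t,\rho x),\qquad\rho>0.
\ee
The \emph{solitons} are the solutions
\be\label{soliton}
\pm c^{\frac14}Q\big(\sqrt c\,(x-ct-x_0)\big),\qquad c>0,\ x_0\in\R,
\ee
where $Q(x)=3^{\frac14}\cosh^{-\frac12}(2x)$ solves $Q''+Q^5=Q$. All of them have mass $\|Q\|_{L^2}^2$ and zero energy.

In its strong form, the \emph{soliton resolution conjecture} predicts that every solution which stays bounded in $H^1$
as $t\to+\infty$ can be written as
\be\label{SRC}
u(t)=\sum_{j=1}^N\frac{\pm1}{\lambda_j^{\frac12}(t)}\,Q\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big)+e^{-t\pa_x^3}u_++o_{L^2}(1),
\ee
for some $u_+\in L^2$ and some parameters $\lambda_j(t)>0$, $x_j(t)\in\R$.
The mass which is not radiated would then be an integer multiple of $\|Q\|_{L^2}^2$.

We prove that this is false: equation~\eqref{kdv} has a second kind of bubble. Set
\[
\kappa=\Big(\frac{24}5\Big)^{\frac14},\qquad
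\ell=\Big(\frac{3\sqrt{17}}{5\pi}\Big)^{\frac13},\qquad
y_0=\frac9{\ell^3},\qquad \lambda(t)=\ell\,t^{\frac13}.
\]
The \emph{oscillating bubble} with frequency $\xi>0$ and phase $\gamma\in\R$ is the function
\[
W_{\xi,\gamma}(t,x)=\frac{\kappa}{\lambda^{\frac12}(t)}\,Q\Big(\frac{x+3\xi^2t}{\lambda(t)}-y_0\Big)
\cos\big(\xi x+\xi^3t-y_0\xi\lambda(t)+\gamma\big).
\]

\begin{theorem}\label{thm:main}
Let $K\geq1$, $\xi_1>\cdots>\xi_K>0$ and $\gamma_1,\ldots,\gamma_K\in\R$.
Let $N\geq0$ and let $R_1,\ldots,R_N$ be solitons~\eqref{soliton} with distinct speeds.
Let $u_+$ be a real function, possibly zero, such that $\widehat u_+\in\C_c^\infty(\R\setminus\{0,\pm\xi_1,\ldots,\pm\xi_K\})$.
Then there exist $T_0,C>0$ and a solution $u\in\C([T_0,+\infty),H^1)$ of~\eqref{kdv} such that, for all $t\geq T_0$,
\be\label{main}
\bigg\|u(t)-\sum_{k=1}^KW_{\xi_k,\gamma_k}(t)-\sum_{j=1}^NR_j(t)-e^{-t\pa_x^3}u_+\bigg\|_{H^1}\leq Ct^{-\frac13}.
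\ee
Its mass and energy are
\[
\|u\|_{L^2}^2=\Big(N+\sqrt{\tfrac65}\,K\Big)\|Q\|_{L^2}^2+\|u_+\|_{L^2}^2,\qquad
E(u)=\frac12\sqrt{\tfrac65}\,\|Q\|_{L^2}^2\sum_{k=1}^K\xi_k^2+\frac12\|\pa_xu_+\|_{L^2}^2.
\]
\end{theorem}

The case $K=1$, $N=0$, $u_+=0$ already contradicts~\eqref{SRC}.
This solution tends to zero uniformly, at the rate $t^{-\frac16}$, and contains no soliton at any scale.
It does not scatter either, since $|\widehat u(t)|^2$ converges to a sum of two Dirac masses.
In fact, \eqref{SRC} cannot be repaired by adding other fixed profiles, by correcting the phase of the linear wave,
or by passing to a sequence of times.

\begin{corollary}[Failure of soliton resolution]\label{cor:main}
Let $u$ be given by Theorem~\ref{thm:main}, let $t_n\to+\infty$ and let $\phi_1,\ldots,\phi_L\in L^2$.
Let $f_{l,n}$ be any functions such that
$|\widehat f_{l,n}(\zeta)|=\lambda_{l,n}^{\frac12}|\widehat\phi_l(\lambda_{l,n}\zeta)|$ for some $\lambda_{l,n}>0$. Then
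\[
\liminf_{n\to+\infty}\bigg\|u(t_n)-\sum_{l=1}^Lf_{l,n}\bigg\|_{L^2}^2\geq\sqrt{\tfrac65}\,K\,\|Q\|_{L^2}^2.
\]
In particular, \eqref{SRC} holds along no sequence of times.
\end{corollary}

We expect oscillating bubbles to be unstable, and Theorem~\ref{thm:main} does not contradict
the version of the conjecture restricted to generic data (see~\cite{Tao09}).
It is also compatible with weaker versions, in which the remainder is only measured in $L^\infty$ or in a region $x>\beta t$ with $\beta>0$.
It gives no information on the quantization of the mass at a finite blow up time.

\subsection{Previous results on bubbles for critical (gKdV)}

Multi-solitons of~\eqref{kdv} were constructed by Martel~\cite{Ma}, and C\^ote~\cite{Co} added a linear wave to them.
Martel, Merle and Rapha\"el~\cite{MMR1,MMR2,MMR3} classified the dynamics near one soliton for data decaying on the right,
and found the minimal mass blow up solution and a range of exotic rates.
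Combet and Martel~\cite{CM2} glued any number of minimal mass bubbles, and their work was the starting point of the present one.
More recently, Martel and Pilod obtained solitons which flatten as $t\to+\infty$~\cite{MP1}
and solitons which concentrate at a finite point~\cite{MP2,MP3}.
Lan and Yuan~\cite{LY1,LY2} constructed strongly interacting groups of two and three bubbles.
In all these works, the scales and positions may behave in unusual ways, but each bubble is a rescaled copy of $\pm Q$.

Oscillating bubbles come from a different source.
On suitable finite time intervals, the envelope of a wide wave packet for~\eqref{kdv}
follows the quintic nonlinear Schr\"odinger equation (NLS); see~\cite{CCT,Tao07a}.
Killip, Kwon, Shao and Visan~\cite{KKSV} computed that the ground state of (NLS) corresponds to the mass
$\sqrt{6/5}\,\|Q\|_{L^2}^2$ for~\eqref{kdv}.
By their results and Dodson's theorem~\cite{Do}, a packet with a given envelope of smaller mass scatters if it is wide enough.
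At the threshold mass, (NLS) alone cannot decide the behavior of the packet,
because its ground state may be rescaled at no cost in mass or energy.
The outcome depends on terms which the approximation neglects.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

Take $\xi=1$, and consider a packet of width $\lambda\gg1$ whose envelope is the ground state of (NLS).
Its width formally obeys a conservation law of the form
\be\label{law}
\frac{\pi^2}{384}\,\dot\lambda^2+\Big(\frac{11}8-\frac{43}{48}-\frac{1539}{3200}\Big)\frac1{\lambda^4}=\text{constant}.
\ee
The first two fractions in the parentheses come from the dispersion relation, and the last one from the third and fifth harmonics.
Their sum is $-\frac{17}{9600}$. Since it is negative, \eqref{law} with zero constant has the solution $\lambda=\ell t^{\frac13}$.
In Section~\ref{sec:approx}, we derive this law and solve the equation to all orders in $\lambda^{-1}$.
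The solvability conditions are deduced from three conservation laws.

The main difficulty is to control the remainder for all large times.
The linearized equation has a potential of size $t^{-\frac23}$.
A direct energy estimate therefore loses a factor $\exp(Ct^{\frac13})$, which no expansion of finite order can absorb.
The usual combinations of mass and energy do not help, since the bubble travels to the left, inside the region filled by radiation.
We use instead an energy whose quadratic part has the symbol
\be\label{omega}
\omega(\zeta)=\zeta^2-1+2\,\frac{\sin\pi\zeta}{\pi\zeta}.
\ee
It is nonnegative and vanishes only at $\zeta=\pm1$.
Its last term is an average over one wavelength, and it produces the cancellation which reduces the loss to a fixed power of $t$
(Lemma~\ref{lem:energy}).
These energies are then glued in space, and the solution is obtained as a limit of solutions defined backwards in time.

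\subsection{Previous results for related models}

For the energy critical wave equation, the analogue of~\eqref{SRC} holds for all bounded solutions
along a sequence of times in dimensions three to five~\cite{DJKM}, and for all large times in the radial case; see~\cite{JL} and its references.
For some Schr\"odinger equations in high dimension, Tao~\cite{Tao07b} proved a version in which the profiles range over a compact set.
Corollary~\ref{cor:main} shows that none of these statements has a counterpart for~\eqref{kdv}.

Several ingredients of the proof are borrowed from earlier work.
Expansions in harmonics are standard in modulation theory~\cite{KSM}.
The fact that a small perturbation of the critical (NLS) selects a law for the scale was developed formally in~\cite{FP},
and rigorously, for minimal mass blow up, in~\cite{LMR}.
The backward compactness argument originates in~\cite{Me,Ma}, and we use it as in~\cite{CM2}.
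Absorbing a polynomial loss by an approximation of high order is an idea found in~\cite{BW,KMR}.

\subsection{Notation}

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and the norm of $L^2(\R)$,
and $\Lambda=\frac12+y\pa_y$. The subscripts $t$ and $x$ denote derivatives. We set
\[
\E(w)=\pa_tw+\pa_x(\pa_{xx}w+w^5).
\]
An integer $q\geq12$ will measure the precision of the approximate solution.
All estimates hold for $t\geq T_0$, where $T_0$ is large and depends on $q$.
The constants implied by $\lesssim$, $\approx$ and $O(\cdot)$ may depend on the data of Theorem~\ref{thm:main}, but \emph{not on $q$}.
We write $O_q$ when such a dependence is allowed, and $O(t^{-\infty})$ for a quantity which is $O_{q,A}(t^{-A})$ for every $A$.

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{The linearized operators}

Let $L_+=-\pa_{yy}+1-5Q^4$ and $L_-=-\pa_{yy}+1-Q^4$.
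The following properties are classical; see~\cite{We}.

\begin{lemma}[Properties of $L_\pm$]\label{lem:L}
\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\ker L_+=\R Q'$ and $\ker L_-=\R Q$. Any Schwartz function orthogonal to $\ker L_\pm$
is the image by $L_\pm$ of a Schwartz function.
\item $L_+\Lambda Q=-2Q$, \ $L_-(yQ)=-2Q'$, \ $L_-(y^2Q)=-4\Lambda Q$ \ and \ $L_-Q'=4Q^4Q'$.
\item There exists $c_0>0$ such that, for all $g=(g_1,g_2)\in H^1\times H^1$,
\[
\la L_+g_1,g_1\ra+\la L_-g_2,g_2\ra\geq c_0\|g\|_{H^1}^2
-\frac1{c_0}\big(\la g_1,Q\ra^2+\la g_1,\Lambda Q\ra^2+\la g_1,Q'\ra^2+\la g_2,Q\ra^2\big).
\]
\end{enumerate}
\end{lemma}

The integrals over $\R$ of $\cosh^{-1}$, $\cosh^{-3}$, $\cosh^{-5}$ and $y^2\cosh^{-1}y$ are
$\pi$, $\frac\pi2$, $\frac{3\pi}8$ and $\frac{\pi^3}4$.
With $m=\int Q^2$, and using $Q''=Q-Q^5$, we get
\be\label{integrals}
\int(Q')^2=\frac m2,\quad\int(Q'')^2=\frac{11m}8,\quad\int yQQ'''=\frac{3m}4,\quad
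\int Q^{10}=\frac{27m}8,\quad\int y^2Q^2=\frac{\pi^2m}{16}.
\ee

\subsection{Profile of one oscillating bubble}

Let $\X$ be the space of finite sums
\[
F(y,\theta)=\sum_{n\geq1\text{ odd}}f_n(y)\cos n\theta+g_n(y)\sin n\theta
\]
with real Schwartz coefficients, endowed with the scalar product $(F,\tilde F)=\frac1\pi\int_0^{2\pi}\int_\R F\tilde F\,dy\,d\theta$.
It is stable under products of five elements.
We write $\X=\X_1\oplus\X_*$, where $\X_1$ corresponds to $n=1$ and $\X_*$ to $n\geq3$,
and we denote by $\Pi_1$ and $\Pi_*$ the two projections.

Given parameters $h>0$, $\sigma,\gamma\in\R$, and a polynomial $F$ in $h$ with coefficients in $\X$, we define a function of $x$ by
\[
[F](x)=h^{\frac12}F(h,y,\theta),\qquad y=h(x-\sigma),\quad\theta=x+\gamma.
\]
Thus $h$ is the inverse of the width, and $\pa_x[F]=[DF]$ with $D=\pa_\theta+h\pa_y$.
We let the parameters evolve according to
\be\label{ode}
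\dot h=h^3b(h),\qquad\dot\sigma=-3+3h^2-hv(h),\qquad\dot\gamma=1-3h^2,
\ee
where $b$ and $v$ are to be chosen. With $\D=h\pa_h+\Lambda$, we then have
\be\label{dt}
\pa_t[F]=\big[h^2b\,\D F+(1-3h^2)DF+(2+hv)h\pa_yF\big].
\ee
Hence $\E([U])=[\Theta]$, where
\[
\Theta=h^2b\,\D U+(1-3h^2)DU+(2+hv)h\pa_yU+D^3U+h^2D(U^5).
\]
We first solve $\Theta=0$ in formal power series of $h$.
In this subsection, a subscript $j$ denotes the coefficient of $h^j$, and $O(h^j)$ denotes a series divisible by $h^j$.

\begin{proposition}[Formal profile]\label{prop:formal}
There exist series $A\in\X_1[[h]]$, $B\in\X_*[[h]]$ and odd series $b,v\in\R[[h]]$, with
\[
A_0=\kappa Q\cos\theta,\qquad b_1=-\frac{\sqrt{17}}{5\pi},\qquad v_1=0,
\]
such that $U=A+h^2B$ satisfies $\Theta=0$.
\end{proposition}

\begin{proof}
\textbf{Reformulation.}
The operator $D$ has the inverse $\sum_{j\geq0}(-h\pa_y)^j\pa_\theta^{-j-1}$ on $\X[[h]]$.
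Define the symmetric operators $J=D^{-1}\pa_y$ and $\Omega=-h^{-2}(D^2+1+2hJ)$.
Then $\Theta=-h^2D\F$, where
\[
\F=(\Omega+3)U-U^5-vJU-bD^{-1}\D U.
\]
On $\X_1$, let $G=-\pa_\theta\pa_y$, so that $G(f\cos\theta)=f'\sin\theta$, $G^2=-\pa_{yy}$ and $D=\pa_\theta(1+hG)$.
On this space,
\be\label{Omega}
J=\frac G{1+hG},\qquad\Omega=G^2+\frac{2G^2}{1+hG}=3G^2-2hG^3+2h^2G^4+O(h^3).
\ee
On $\X_*$, we have $h^2\Omega=-(\pa_{\theta\theta}+1)+O(h)$, and $\pa_{\theta\theta}+1$ is invertible.
In particular, $\F\in\X[[h]]$ whenever $U=A+h^2B$.

We look for $U$ invariant under $(h,\theta)\mapsto(-h,-\theta)$. As $b$ and $v$ are odd, $\F$ has the same invariance.
Its coefficients of even index thus contain only cosines, and those of odd index only sines.

Since $16\cos^5\theta=10\cos\theta+5\cos3\theta+\cos5\theta$ and $\kappa^4=\frac{24}5$, we have
\[
A_0^5=\kappa Q^5\Big(3\cos\theta+\frac32\cos3\theta+\frac3{10}\cos5\theta\Big).
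\]
Therefore $\F_0=0$ if we take
\[
B_0=\kappa Q^5\Big(\frac3{16}\cos3\theta+\frac1{80}\cos5\theta\Big).
\]
For $F=f\cos\theta+g\sin\theta$, let
\be\label{bbL}
\mathbb LF=3(-\pa_{yy}+1)F-\Pi_1(5A_0^4F)=3L_+f\cos\theta+3L_-g\sin\theta.
\ee
For $j\geq1$, we then have
\be\label{Fj}
\F_j=\mathbb LA_j-\kappa(v_jQ'+b_j\Lambda Q)\sin\theta-(\pa_{\theta\theta}+1)B_j-\Pi_*(5A_0^4A_j)+\mathcal R_j,
\ee
where $\mathcal R_j$ depends only on the coefficients of $A,B,b,v$ of index less than $j$.
By Lemma~\ref{lem:L} and parity, the equation $\F_j=0$ can be solved for $A_j$, and then for $B_j$, provided that
\be\label{solv}
(\mathcal R_j,\pa_\theta A_0)=0\quad\text{if $j$ is odd},\qquad(\mathcal R_j,\pa_yA_0)=0\quad\text{if $j$ is even}.
\ee

\smallskip
\textbf{Conservation laws.}
Consider the real series
\[
M=\frac12(U,U),\qquad I=\frac12(JU,U),\qquad S=\frac12((\Omega+3)U,U)-\frac16(U^5,U).
\]
By the invariance of $U$, $M$ and $S$ are even and $I$ is odd. We claim that
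\begin{align}
(\F,DU)&=b\,h\pa_hM,\label{I1}\\
(\F,\pa_yU)&=b\,(h\pa_h+1)I,\label{I2}\\
(\F,\D U)&=(h\pa_h+2)S-6M-v\,(h\pa_h+1)I.\label{I3}
\end{align}
Indeed, $\Lambda$ is antisymmetric, and $\D$ commutes with $h\pa_y$, hence with $hJ$ and $h^2\Omega$.
Using also $(U^5,\Lambda U)=\frac13(U^5,U)$, we find
\[
(U,\D U)=h\pa_hM,\quad(JU,\D U)=(h\pa_h+1)I,\quad(\Omega U-U^5,\D U)=(h\pa_h+2)(S-3M).
\]
As $D^{-1}$ is antisymmetric, \eqref{I3} follows.
Moreover, $(\Omega+3)U-U^5-vJU$ is orthogonal to $\pa_yU$ and to $\pa_\theta U$.
Only the last term of $\F$ thus contributes to the left-hand sides of~\eqref{I1} and~\eqref{I2}, and these identities follow as well.

\smallskip
\textbf{Induction.}
Let $j\geq1$ be odd. Assume that the coefficients of index less than $j$ have been chosen so that
\be\label{Hj}
\F=O(h^j),\qquad M-M_0=O(h^j),\qquad I=O(h^j).
\ee
These conditions do not involve the other coefficients, which we set to zero until they are chosen. They hold for $j=1$.

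By~\eqref{I1}, \eqref{Hj} and $b=O(h)$, the condition~\eqref{solv} holds at order $j$.
For any $b_j$ and $v_j$, we can therefore solve $\F_j=0$. By Lemma~\ref{lem:L}~(ii), we may take
\be\label{gj}
A_j=\kappa g_j\sin\theta,\qquad g_j=g_j^0-\frac{v_j}6\,yQ-\frac{b_j}{12}\,y^2Q,
\ee
with $g_j^0$ independent of $b_j$ and $v_j$.
Up to known terms, $I_j$ equals $\kappa^2\la Q',g_j\ra$, that is, $\frac1{12}\kappa^2mv_j$.
We choose $v_j$, independently of $b_j$, so that $I_j=0$. Then $I=O(h^{j+2})$.
By~\eqref{I2}, the condition~\eqref{solv} holds at order $j+1$, and we solve $\F_{j+1}=0$.
Now~\eqref{I3} gives
\[
6M_{j+1}=(j+3)S_{j+1}.
\]
To obtain~\eqref{Hj} with $j+2$ in place of $j$, it only remains to choose $b_j$ so that $S_{j+1}=0$.

\smallskip
\textbf{Choice of $b_1$.}
By~\eqref{Omega}, $\Pi_1\mathcal R_1=-2G^3A_0=2\kappa Q'''\sin\theta$.
Since $Q'''=Q'-5Q^4Q'$, the equation $3L_-g_1^0=-2Q'''$ is solved by
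\[
g_1^0=\frac13\,yQ+\frac56\,Q'.
\]
By~\eqref{integrals},
\[
\la Q',g_1^0\ra=\frac m4,\qquad\la Q''',g_1^0\ra=\Big(\frac14-\frac{55}{48}\Big)m=-\frac{43}{48}\,m.
\]
Thus $I_1=\kappa^2\big(\la Q',g_1\ra-\frac12\int(Q')^2\big)=\frac1{12}\kappa^2mv_1$, and $v_1=0$.
As $\Pi_1\F_0=0$, the coefficient $A_2$ does not contribute to $S_2$, and
\begin{align*}
S_2&=(G^4A_0,A_0)-2(G^3A_0,A_1)+\frac12(\mathbb LA_1,A_1)-\frac12(A_0^5,B_0)\\
&=\kappa^2\bigg[\int(Q'')^2+2\la Q''',g_1\ra+\frac32\la L_-g_1,g_1\ra-\frac12\Big(\frac9{32}+\frac3{800}\Big)\int Q^{10}\bigg].
\end{align*}
By~\eqref{gj}, parity, and $\la L_-(y^2Q),y^2Q\ra=4\int y^2Q^2$,
\[
2\la Q''',g_1\ra+\frac32\la L_-g_1,g_1\ra=\la Q''',g_1^0\ra+\frac{b_1^2}{24}\int y^2Q^2.
\]
Inserting~\eqref{integrals}, we obtain
\be\label{S2}
\frac{S_2}{\kappa^2m}=\frac{\pi^2}{384}\,b_1^2+\frac{11}8-\frac{43}{48}-\frac{1539}{3200}
=\frac{\pi^2}{384}\,b_1^2-\frac{17}{9600}.
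\ee
This vanishes for $b_1=-\sqrt{17}/(5\pi)$.

\smallskip
\textbf{Choice of $b_j$ for $j\geq3$.}
Let $U$ be the series obtained above with $b_j=0$, and $\tilde U$ the one obtained with an arbitrary $b_j$. By~\eqref{gj},
\[
\tilde U-U=-\frac{\kappa b_j}{12}\,h^jy^2Q\sin\theta+O(h^{j+1}),\qquad\Pi_*(\tilde U-U)=O(h^{j+2}).
\]
The gradient of $S$ at $U$ is
\[
\F+vJU+bD^{-1}\D U=h\,\kappa b_1\Lambda Q\sin\theta+O(h^2).
\]
The terms of $S(\tilde U)-S(U)$ which are at least quadratic in $\tilde U-U$ are $O(h^{2j})$, and $2j>j+1$. Hence
\[
S_{j+1}(\tilde U)=S_{j+1}(U)+\frac{\kappa^2b_1b_j}{12}\int y^2Q^2.
\]
Since $b_1\neq0$, this vanishes for one value of $b_j$, and the induction is complete.
\end{proof}

\begin{remark}
The sign of the constant in~\eqref{S2} is delicate: it would be reversed if the fifth harmonic were ignored.
As a check on the method, which is not used below, the same computation for the cubic nonlinearity gives
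$\frac7{15}-\frac3{10}-\frac2{15}=\frac1{30}$.
This agrees with the expansion of the action of the explicit breathers of the modified KdV equation.
\end{remark}

\subsection{Approximate multi-bubble}\label{sec:multi}

Fix $q\geq12$. We truncate the series $A,B,b,v$ after the order $6q+2$, and keep the same notation.
Then $\Theta$ is a polynomial in $h$ divisible by $h^{6q+1}$.
The estimates below involve only finitely many Schwartz seminorms of $h^{-1}(A-A_0)$, of $B$,
and of their derivatives by $h\pa_h$, as well as bounds on $h^{-1}b$ and $h^{-3}v$.
As $h\to0$, these quantities have limits which do not depend on $q$.
This is why the constants are independent of $q$ once $T_0$ is large.

Since $b_1=-\frac13\ell^3$, the first equation of~\eqref{ode} reads $\frac d{dt}h^{-3}=\ell^3+O_q(h^2)$.
It has a solution with $h(t)=\lambda^{-1}(t)(1+O_q(t^{-\frac23}))$, and in particular $h^3\approx t^{-1}$.
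As $hv=O(h^4)$, for any $\gamma_0\in\R$ we can choose the constants of integration so that
\[
\sigma(t)=-3t+y_0\lambda(t)+O_q(t^{-\frac13}),\qquad\gamma(t)=t-y_0\lambda(t)+\gamma_0+O_q(t^{-\frac13}).
\]
The function $V=[U]$ then satisfies
\be\label{VW}
\|V(t)-W_{1,\gamma_0}(t)\|_{H^1}=O_q(t^{-\frac13}).
\ee
We attach to it the velocity $\nu=-3$ and the two families
\[
(Y_1,Y_2,Y_3)=(\pa_tV,\ \pa_\sigma V,\ \pa_\gamma V),\qquad(Z_1,Z_2,Z_3)=([\D U],\ [\pa_yU],\ [\pa_\theta U]).
\]

\begin{lemma}[Estimates on one bubble]\label{lem:V}
\leavevmode
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Equations:}
$\|\E(V)\|_{H^1}+\|\pa_tY_i+\pa_x(\pa_{xx}Y_i+5V^4Y_i)\|_{H^1}+|\la Y_i,V\ra|\leq t^{-2q}$.
\item \emph{Bases:} $(Y_i)$ and $(Z_i)$ are bases of the same space, and both change of basis matrices are $O(t)$.
The Gram matrix of $(Z_i)$ has a bounded inverse.
\item \emph{Size and localization:} in $H^3$, the functions $V,\pa_tV,Z_i,\pa_tZ_i$ are $O(1)$, and $Y_i,\pa_tY_i$ are $O(t)$.
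For any $\delta>0$, all of them are $O(t^{-\infty})$ in $H^3(|x-\nu t|\geq\delta t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (iii) holds because the profiles are Schwartz in $y$, $h\approx t^{-\frac13}$ and $|\sigma+3t|\lesssim t^{\frac13}$.
By repeated integration by parts in the oscillating terms,
\be\label{average}
\la[F],[\tilde F]\ra=\tfrac12(F,\tilde F)+O(t^{-\infty}).
\ee
The profiles $\Lambda A_0$, $\pa_yA_0$ and $\pa_\theta A_0$ are orthogonal and nonzero, which gives the statement on the Gram matrix.
The rest of (ii) follows from
\[
Y_1=h^2bZ_1-h\dot\sigma Z_2+\dot\gamma Z_3,\qquad Y_2=-hZ_2,\qquad Y_3=Z_3,\qquad h^2|b|\approx t^{-1}.
\]
The system~\eqref{ode} is unchanged when constants are added to $\sigma$ and $\gamma$.
We may thus differentiate $\E(V)=[\Theta]$ with respect to $t$, $\sigma$ and $\gamma$, and this gives the first two bounds in (i).
Finally, $\la Y_1,V\ra=\la\E(V),V\ra$, while $\la Y_2,V\ra$ and $\la Y_3,V\ra$ are $O(t^{-\infty})$ by~\eqref{average}.
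\end{proof}

Lemma~\ref{lem:V} also holds for the soliton $V=Q(x-t)$, with $\nu=1$ and
\be\label{solYZ}
Z_1=Q'(x-t),\qquad Z_2=(\Lambda Q)(x-t),\qquad Y_1=Z_1,\qquad Y_2=Z_2-2tZ_1.
\ee
This follows from $L_+Q'=0$, $L_+\Lambda Q=-2Q$ and $\la\Lambda Q,Q\ra=0$. For the soliton we set $h=1$.

We now apply the symmetries of~\eqref{kdv} to these two models.
For $1\leq k\leq K$, let $V_k$ be the image of $[U]$, with $\gamma_0=\gamma_k$, by the scaling~\eqref{scaling} with $\rho=\xi_k$.
For $1\leq j\leq N$, let $V_{K+j}=R_j$.
We denote by $Y_{k,i}$, $Z_{k,i}$, $h_k$ and $\nu_k$ the corresponding objects.
The velocities $\nu_k$ are the numbers $-3\xi_k^2$ and the speeds of the solitons, so they are distinct.
It remains to treat the linear wave.

\begin{lemma}[Radiation]\label{lem:rad}
There exist a compact set $\Sigma\subset\R\setminus\{\nu_1,\ldots,\nu_{K+N}\}$ and a smooth real function $V_0$,
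supported in $\{x/t\in\Sigma\}$, such that $V_0$ and its derivatives of order at most $4$ are $O(t^{-\frac12})$, and
\[
\|\E(V_0)\|_{H^1}\leq t^{-2q},\qquad\|V_0(t)-e^{-t\pa_x^3}u_+\|_{H^1}=O_q(t^{-1}).
\]
\end{lemma}

\begin{proof}
Let $\Sigma=\{-3\zeta^2:\zeta\in\operatorname{supp}\widehat u_+\}$.
For $x<0$, let $\varrho=(-x/3t)^{\frac12}$ and $\Phi=-2t\varrho^3$, so that $\Phi_x=\varrho$ and $\Phi_t=\varrho^3$.
Let $\mathcal W_\alpha$ be the set of finite sums of terms $t^{-\alpha-j}\operatorname{Re}(a(\varrho)e^{in\Phi})$,
where $j\geq0$ is an integer, $n\geq1$ is odd, and $a$ is smooth and supported in $\operatorname{supp}\widehat u_+\cap(0,+\infty)$.
By stationary phase, $e^{-t\pa_x^3}u_+=w+O_{H^1}(t^{-1})$ for some
$w=t^{-\frac12}\operatorname{Re}(a_0(\varrho)e^{i\Phi})\in\mathcal W_{1/2}$.

Since $(\pa_t-3\varrho^2\pa_x)\varrho=0$ and $\varrho\varrho_x=-\frac1{6t}$, we have
\[
(\pa_t+\pa_x^3)\operatorname{Re}(t^{-\alpha}ae^{in\Phi})\in
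\begin{cases}
(\frac12-\alpha)\,t^{-\alpha-1}\operatorname{Re}(ae^{i\Phi})+\mathcal W_{\alpha+2}&\text{if }n=1,\\[2pt]
(n-n^3)\,t^{-\alpha}\operatorname{Re}(i\varrho^3ae^{in\Phi})+\mathcal W_{\alpha+1}&\text{if }n\geq3.
\end{cases}
\]
In particular $\E(w)\in\mathcal W_{5/2}$.
Suppose that $\E(w)\in\mathcal W_\alpha$ with $\alpha\geq\frac52$.
We cancel the terms of order $t^{-\alpha}$ by adding to $w$ a term of order $t^{1-\alpha}$ with $n=1$
and terms of order $t^{-\alpha}$ with $n\geq3$.
This changes $\pa_x(w^5)$ by an element of $\mathcal W_{\alpha+1}$, so the new error belongs to $\mathcal W_{\alpha+1}$.
Finitely many steps give $V_0$.
\end{proof}

From now on, $\sum_k$ means $\sum_{k=1}^{K+N}$. We set
\[
\V=V_0+\sum_kV_k,\qquad\pp=5\V^4,\qquad p_k=5V_k^4.
\]
By Lemma~\ref{lem:V}~(iii) and Lemma~\ref{lem:rad}, a product of functions attached to two different indices is $O(t^{-\infty})$.
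We use this fact repeatedly. It gives
\be\label{errV}
\|\E(\V)\|_{H^1}+\|\pa_tY_{k,i}+\pa_x(\pa_{xx}Y_{k,i}+\pp Y_{k,i})\|_{H^1}\lesssim t^{-2q},
\ee
and
\be\label{potential}
\pp-\sum_kp_k\ \text{ and its first derivatives in $t$ and $x$ are $O(t^{-2})$ in $L^\infty$.}
\ee

\section{Proof of Theorem~\ref{thm:main}}

The theorem will follow by compactness from the next proposition.

\begin{proposition}[Uniform estimates]\label{prop:uniform}
There exist $q\geq12$ and $T_0>0$ such that the following holds.
For every integer $n>T_0$, the solution $u_n$ of~\eqref{kdv} with $u_n(n)=\V(n)$ is defined on $[T_0,n]$, and on this interval
\[
\|u_n(t)-\V(t)\|_{H^1}\leq t^{5-q}.
\]
\end{proposition}

\subsection{An energy adapted to one bubble}\label{sec:one}

We return to the model bubble $V=[U]$, and set $p=5V^4$. Define
\[
\mathcal Af(x)=\frac1{2\pi}\int_{-\pi}^\pi f(x+s)\,ds,\qquad\psi(t,x)=\tanh^2\Big(\frac xt+3\Big),
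\]
and the symmetric operators
\[
\M=2\mathcal A-1+3h^2+\psi,\qquad\LL=-\pa_{xx}+\M-p.
\]
The weight $\psi$ is only needed to glue several bubbles.
The operator $\LL_0=-\pa_{xx}-1+2\mathcal A$ has the symbol $\omega$ defined in~\eqref{omega}. We claim that
\be\label{symbol}
|\omega(1+s)-3s^2|\lesssim|s|^3,\qquad\omega(\zeta)\approx\frac{(\zeta^2-1)^2}{1+\zeta^2}.
\ee
The first estimate is a Taylor expansion. For the second one, write
\[
\omega(\zeta)=(1-\zeta^2)\Big(2\prod_{j\geq2}\big(1-\zeta^2/j^2\big)-1\Big).
\]
The product is strictly decreasing on $[0,2]$ and equals $\frac12$ at $\zeta=1$.
Thus $\omega>0$ on $[0,2]\setminus\{1\}$, and the case $|\zeta|\geq2$ is clear.

In view of~\eqref{symbol}, we introduce
\[
|f|_*=\|f_{xx}+f\|_{H^{-1}}\approx\la\LL_0f,f\ra^{\frac12},\qquad
\NN(f)^2=|f|_*^2+h^2\|f\|^2+\int\psi f^2.
\]
The derivative of $\la\LL f,f\ra$ along the linearized flow $f_t+(f_{xx}+pf)_x=0$ is the quadratic form
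\be\label{defQ}
\QQ(f)=\la\M_tf,f\ra-\int p_tf^2-2\la\M f,(f_{xx}+pf)_x\ra.
\ee

\begin{lemma}\label{lem:energy}
For all $t\geq T_0$ and $f\in H^3$, the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item \emph{Norms:} $t^{-\frac13}\|f\|_{H^1}\lesssim\NN(f)\lesssim\|f\|_{H^1}$.
Moreover, $\|\varphi(\cdot/t)f\|_{H^1}\lesssim\NN(f)$ for any fixed $\varphi\in W^{2,\infty}$ such that $\varphi(\nu)=0$.
\item \emph{Coercivity:} there exist $c,C>0$, independent of $q$, such that
\[
\la\LL f,f\ra\geq c\,\NN(f)^2-C\Big(\la f,V\ra^2+\sum_i\la f,Z_i\ra^2\Big).
\]
\item \emph{Time variation:} $|\QQ(f)|\lesssim t^{-1}\NN(f)^2$.
\item \emph{Modulation directions:}
\[
|\la f,\pa_tZ_i+\pa_x^3Z_i+p\,\pa_xZ_i\ra|\lesssim h\,\NN(f),\qquad
|\la\LL f,Z_i\ra|\lesssim(ht)^{-1}\NN(f)+|\la f,V\ra|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first statement follows from $\|f\|_{H^1}\approx|f|_*+\|f\|$. Writing $\varphi$ for $\varphi(x/t)$, we have
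\[
(\pa_{xx}+1)(\varphi f)=\varphi\,(f_{xx}+f)+2(\varphi_xf)_x-\varphi_{xx}f.
\]
Hence $|\varphi f|_*\lesssim|f|_*+t^{-1}\|f\|$. As $\varphi^2\lesssim\psi$, we also have $\|\varphi f\|\lesssim\NN(f)$.

\smallskip
(ii) Let $r\in(0,\frac12)$ be a small constant. Write $f=f^\flat+f^\sharp$, where the Fourier transform of $f^\flat$
is the restriction of $\widehat f$ to $\{||\zeta|-1|\leq r\}$.
Then $f^\flat=[g_1\cos\theta+g_2\sin\theta]$, for real functions $g_1,g_2$ of $y$ with Fourier support in $[-r/h,r/h]$.
By Plancherel's formula and~\eqref{symbol},
\[
\|f^\flat\|^2=\frac12\|g\|^2,\qquad\la\LL_0f^\flat,f^\flat\ra=\frac32(1+O(r))\,h^2\|g'\|^2.
\]
We fix $r$ so that this $O(r)$ term is at most $\frac12\min(c_0,1)$ in absolute value. Then
\[
\la\LL_0f^\sharp,f^\sharp\ra\approx\|f^\sharp\|_{H^1}^2,\qquad
\NN(f)^2\approx h^2\|g\|_{H^1}^2+\|f^\sharp\|_{H^1}^2+\int\psi f^2.
\]
We have $p=24h^2Q^4(y)\cos^4\theta+O(h^3)$ and $h^2\|f\|\|f^\sharp\|\lesssim h\,\NN(f)^2$. Therefore
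\begin{align*}
\int pf^2&=24h^2\int Q^4\cos^4\theta\,(g_1\cos\theta+g_2\sin\theta)^2\,dy+O(h\,\NN(f)^2)\\
&=\frac32h^2\int Q^4(5g_1^2+g_2^2)\,dy+O(h\,\NN(f)^2).
\end{align*}
In the last step, we used $\theta=y/h+\sigma+\gamma$ and integrated the oscillating terms by parts once, which makes them $O(h^3\|g\|_{H^1}^2)$.
Altogether,
\[
\la\LL f,f\ra\geq\frac32h^2\Big(\la L_+g_1,g_1\ra+\la L_-g_2,g_2\ra-\frac{c_0}2\|g'\|^2\Big)
+\la\LL_0f^\sharp,f^\sharp\ra+\int\psi f^2-Ch\,\NN(f)^2.
\]
For a fixed $F\in\X_1$, we have $\|[F]^\sharp\|\lesssim h$.
Thus, up to errors $O(h\|f\|)$, the scalar products of $f$ with $V,Z_1,Z_2,Z_3$ are
$\frac\kappa2$ times $\la g_1,Q\ra$, $\la g_1,\Lambda Q\ra$, $\la g_1,Q'\ra$ and $-\la g_2,Q\ra$.
Lemma~\ref{lem:L}~(iii) gives the conclusion for $h$ small.

\smallskip
(iii) Write $\QQ=\QQ^{\mathrm I}+\QQ^{\mathrm{II}}$, where $\QQ^{\mathrm{II}}$ gathers the terms containing $\psi$.
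Set $f^\pm=f(\cdot\pm\pi)$. Since $\mathcal A$ is a symmetric convolution operator and $2\pa_x\mathcal Af=\frac1\pi(f^+-f^-)$,
\[
\QQ^{\mathrm I}(f)=\int\big(6h\dot h-p_t+(1-3h^2)p_x\big)f^2+\frac2\pi\int(p-p^+)ff^+.
\]
Using $2ff^+=(f+f^+)^2-f^2-(f^+)^2$, we rewrite this as
\be\label{key}
\QQ^{\mathrm I}(f)=\int\Big(6h\dot h-p_t+(1-3h^2)p_x+\frac{p^+-p^-}\pi\Big)f^2+\frac1\pi\int(p-p^+)(f+f^+)^2.
\ee
We have $p=h^2P(h,y,\theta)$ with $P=5U^4$. As $U$ has only odd harmonics, $P$ is $\pi$-periodic in $\theta$.
Hence $p^\pm=h^2P(h,y\pm\pi h,\theta)$, so that
\[
p-p^+=O(h^3),\qquad\frac{p^+-p^-}\pi=2h^3\pa_yP+O(h^5).
\]
On the other hand, \eqref{ode} and $b=O(h)$ give
\[
p_t-(1-3h^2)p_x=(2+hv)h^3\pa_yP+h^4b\,(2+h\pa_h+y\pa_y)P=2h^3\pa_yP+O(h^5).
\]
The terms of order $h^3$ cancel, and the coefficient of $f^2$ in~\eqref{key} is $O(h^5)$.
Moreover, $\|f+f^+\|\lesssim|f|_*$, because the bounded symbol $1+e^{i\pi\zeta}$ vanishes at $\zeta=\pm1$.
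Thus $|\QQ^{\mathrm I}(f)|\lesssim h^3\NN(f)^2\lesssim t^{-1}\NN(f)^2$.

Integrating by parts, we find
\[
\QQ^{\mathrm{II}}(f)=3\la\psi_xf,f_{xx}+f\ra+\int\Big(\psi_t-3\psi_x-\frac12\psi_{xxx}+\psi_xp-\psi p_x\Big)f^2.
\]
By (i) applied with $\varphi=t\psi_x$, the first term is $O(t^{-1}\NN(f)^2)$.
Next, $|\psi_t-3\psi_x|\leq2t^{-1}\psi$, since $|s(\tanh^2)'(s)|\leq2\tanh^2s$.
Finally, $|x+3t|\lesssim t^{\frac13}(1+|y|)$ implies
\be\label{psismall}
\psi\lesssim h^4(1+|y|)^2,
\ee
so the three remaining coefficients are $O(t^{-1}h^2)$. This proves (iii).

\smallskip
(iv) Each $Z_i$ has the form $[F]$ with $F=F^0+hF^1+h^2F^*$, where $F^0\in\{\Lambda A_0,\pa_yA_0,\pa_\theta A_0\}$,
and $F^1\in\X_1[h]$, $F^*\in\X_*[h]$ are bounded.
On $\X_1$, we have $D^3+D+2h\pa_y=3h^2\pa_\theta\pa_y^2+h^3\pa_y^3$.
By~\eqref{dt} and $p=O(h^2)$, it follows that
\[
\|\pa_tZ_i+\pa_x^3Z_i+p\,\pa_xZ_i\|\lesssim h^2.
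\]
This gives the first estimate.

For the second one, note that any fixed $\tilde F\in\X_*$ satisfies
$[\tilde F]=(\pa_{xx}+1)[(\pa_{\theta\theta}+1)^{-1}\tilde F]+O_{L^2}(h)$, and so
\be\label{high}
|\la f,[\tilde F]\ra|\lesssim\NN(f).
\ee
By~\eqref{symbol} and~\eqref{psismall},
\[
\LL Z_i=h^2\big[3(-\pa_{yy}+1)F^0-5A_0^4F^0\big]+h^2\LL_0[F^*]+O_{L^2}(h^3).
\]
We have $|\la f,\LL_0[F^*]\ra|\lesssim|f|_*$ by the Cauchy--Schwarz inequality.
Using~\eqref{bbL} and~\eqref{high}, we get
\[
\la\LL f,Z_i\ra=h^2\la f,[\mathbb LF^0]\ra+O(h^2\NN(f)).
\]
By Lemma~\ref{lem:L}, $\mathbb LF^0$ is either $0$ or $-6A_0$.
Since $\|[A_0]-V\|\lesssim h$ and $h^2\approx(ht)^{-1}$, the proof is complete.
\end{proof}

For the model soliton, we take $\M=1$ and $\NN(f)=\|f\|_{H^1}$, with $Z_i$ as in~\eqref{solYZ} and $h=1$.
Then $\QQ=0$, and Lemma~\ref{lem:energy} holds by Lemma~\ref{lem:L}.
We transport these objects by the symmetries used in Section~\ref{sec:multi}.
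Under the scaling~\eqref{scaling}, the operator $\M$ is conjugated by the dilation and multiplied by $\rho^2$.
For each $1\leq k\leq K+N$, we obtain $\M_k$, $\LL_k$, $\QQ_k$ and $\NN_k$ which satisfy Lemma~\ref{lem:energy}.

\subsection{The bootstrap setting}

Choose smooth functions $\chi_k$ of $x/t$, constant near $\pm\infty$, such that $\sum_k\chi_k^2=1$ and $\chi_k=1$ near $x/t=\nu_k$.
From now on, the symbols without index refer to the whole configuration:
\[
\M=\sum_k\chi_k\M_k\chi_k,\qquad\LL=-\pa_{xx}+\M-\pp,\qquad\NN(f)^2=\sum_k\NN_k(\chi_kf)^2,
\]
and $\QQ$ is defined by~\eqref{defQ} with this $\M$ and with $\pp$ in place of $p$.
Note that $\M$ is bounded on $L^2$ and on $H^1$, uniformly in time.

The solution $u_n$ is smooth, since $\V(n)$ is. Let $z=\sum_{k,i}a_{k,i}(t)Y_{k,i}$ be the orthogonal projection of $u_n-\V$
onto the span of all the $Z_{k,i}$. We write
\be\label{decomp}
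u_n=\tilde\V+\e,\qquad\tilde\V=\V+z,\qquad\la\e,Z_{k,i}\ra=0.
\ee
By Lemma~\ref{lem:V}, the Gram matrix of the $Z_{k,i}$ is block diagonal up to $O(t^{-\infty})$ and has a bounded inverse.
Thus $a=(a_{k,i})$ is of class $\C^1$. At $t=n$, we have $\e=0$ and $a=0$.

Let $[t_*,n]\subset[T_0,n]$ be an interval on which $u_n$ is defined and
\be\label{BS}
\NN(\e(t))\leq t^{-q},\qquad|a(t)|\leq t^{3-q}.
\ee
We shall improve both bounds by a factor $2$. Set $\mu=\sum_{k,i}\dot a_{k,i}Y_{k,i}$. The equation of $\e$ is
\be\label{eqeps}
\e_t+(\e_{xx}+\pp\e+\Xi)_x+\mu+\Psi=0,
\ee
where $\Xi=(\tilde\V+\e)^5-\tilde\V^5-\pp\e$ and
\[
\Psi=\E(\V)+\sum_{k,i}a_{k,i}\big(\pa_tY_{k,i}+\pa_x(\pa_{xx}Y_{k,i}+\pp Y_{k,i})\big)+\pa_x\big(\tilde\V^5-\V^5-\pp z\big).
\]
From~\eqref{BS}, \eqref{errV}, Lemmas~\ref{lem:V} and~\ref{lem:energy}~(i), and $q\geq12$, we deduce
\be\label{small}
\|\e\|_{H^1}\lesssim t^{\frac13-q},\qquad\|z\|_{H^2}\lesssim t^{4-q},\qquad
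\|\Xi\|_{H^1}+\|\Psi\|_{H^1}\lesssim t^{8-2q}\leq t^{-q-4}.
\ee

\subsection{Estimates of the parameters}

\begin{lemma}\label{lem:param}
Write $\mu=\sum_{k,i}\mu_{k,i}Z_{k,i}$. Then, on $[t_*,n]$,
\[
|\mu_{k,i}|\lesssim h_kt^{-q},\qquad|a|\lesssim t^{2-q},\qquad|\la\e,V_k\ra|\lesssim t^{-q-3}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be $V_k$ or one of the $Z_{k,i}$, with $k\geq1$. By~\eqref{eqeps} and~\eqref{small},
\be\label{test}
\frac d{dt}\la\e,\phi\ra=\la\chi_k\e,\phi_t+\phi_{xxx}+p_k\phi_x\ra-\la\mu,\phi\ra+O(t^{-q-4}).
\ee
For $\phi=Z_{k,i}$, the left-hand side vanishes by~\eqref{decomp}.
Lemma~\ref{lem:energy}~(iv) then gives $|\la\mu,Z_{k,i}\ra|\lesssim h_kt^{-q}$, and the first bound follows by inverting the Gram matrix.
By Lemma~\ref{lem:V}~(ii), $|\dot a|\lesssim t^{1-q}$, and we obtain the second bound by integrating from $t=n$.

For $\phi=V_k$, we have $\phi_t+\phi_{xxx}+p_k\phi_x=\E(V_k)$, and $|\la\mu,V_k\ra|\lesssim t^{-2q}$ by Lemma~\ref{lem:V}~(i).
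The right-hand side of~\eqref{test} is thus $O(t^{-q-4})$, and one more integration gives the last bound.
\end{proof}

\subsection{Estimate of the remainder}

Define
\[
\HH=\int\e_x^2+\la\M\e,\e\ra-\frac13\int\big[(\tilde\V+\e)^6-\tilde\V^6-6\tilde\V^5\e\big].
\]

\begin{lemma}\label{lem:H}
On $[t_*,n]$, we have $\NN(\e)^2\lesssim|\HH|+t^{-2q-1}$ and $|\dot\HH|\lesssim t^{-2q-1}$.
\end{lemma}

\begin{proof}
Set $\e_k=\chi_k\e$. By~\eqref{small}, $t^{-2}\|\e\|_{H^1}^2\lesssim t^{-2q-1}$, so errors of this size are harmless.

\smallskip
\textbf{Coercivity.}
Since $\sum_k\chi_k^2=1$, we have $\int\e_x^2=\sum_k\int(\pa_x\e_k)^2+O(t^{-2}\|\e\|^2)$.
Together with~\eqref{potential} and~\eqref{small}, this gives
\[
\HH=\sum_k\la\LL_k\e_k,\e_k\ra+O(t^{-2q-1}).
\]
By~\eqref{decomp} and Lemma~\ref{lem:param}, $\la\e_k,Z_{k,i}\ra$ and $\la\e_k,V_k\ra$ are $O(t^{-q-3})$.
The first estimate follows from Lemma~\ref{lem:energy}~(ii).

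\smallskip
\textbf{Time variation.}
Let $g=\e_{xx}+\pp\e+\Xi$, so that $\e_t=-g_x-\mu-\Psi$. As $\la g,g_x\ra=0$,
\[
\dot\HH=\la\M_t\e,\e\ra-2\la\M\e,g_x\ra+2\la g-\M\e,\mu+\Psi\ra
-2\int\tilde\V_t\big[(\tilde\V+\e)^5-\tilde\V^5-5\tilde\V^4\e\big].
\]
By Lemmas~\ref{lem:V} and~\ref{lem:param}, $\|z_t\|_{L^\infty}\lesssim t^{4-q}$.
The last term is therefore $-\int\pp_t\e^2+O(t^{4-q}\|\e\|^2)$.
Using $g-\M\e=-\LL\e+\Xi$ and~\eqref{small}, we obtain
\be\label{dH}
\dot\HH=\QQ(\e)-2\la\LL\e,\mu\ra+O(t^{-2q-3}).
\ee
By localization, Lemma~\ref{lem:energy}~(iv) and Lemma~\ref{lem:param},
\[
|\la\LL\e,\mu\ra|\leq\sum_{k,i}|\mu_{k,i}|\,|\la\LL_k\e_k,Z_{k,i}\ra|+O(t^{-\infty})
\lesssim\sum_kh_kt^{-q}\big((h_kt)^{-1}t^{-q}+t^{-q-3}\big)\lesssim t^{-2q-1}.
\]
Commuting $\chi_k$ with the derivatives and using~\eqref{potential}, we find
\[
\QQ(\e)=\sum_k\QQ_k(\e_k)+2\sum_k\la\M_k\e_k,r_k\ra+O(t^{-2}\|\e\|_{H^1}^2),
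\]
where
\[
r_k=(\pa_t\chi_k+\pa_x^3\chi_k)\,\e+3\pa_x(\e_x\,\pa_x\chi_k).
\]
The first sum is $O(t^{-1}\NN(\e)^2)$ by Lemma~\ref{lem:energy}~(iii).
To estimate the second one, let $\varphi$ be a smooth compactly supported function of $x/t$ which vanishes at each $\nu_l$
and equals $1$ on a neighborhood of the supports of all the $\chi_l'$.
Writing $\varphi\e=\sum_l(\varphi\chi_l)\e_l$, we deduce from Lemma~\ref{lem:energy}~(i) that $\|\varphi\e\|_{H^1}\lesssim\NN(\e)$.
Hence $\|r_k\|_{H^{-1}}\lesssim t^{-1}\NN(\e)$.
The value of $\M_kf$ at a point depends only on the values of $f$ within a fixed distance of that point. For $t$ large, it follows that
\[
|\la\M_k\e_k,r_k\ra|=|\la\M_k(\varphi\e_k),r_k\ra|\lesssim\|\varphi\e\|_{H^1}\|r_k\|_{H^{-1}}\lesssim t^{-1}\NN(\e)^2.
\]
Inserting these bounds and~\eqref{BS} into~\eqref{dH} gives the second estimate.
\end{proof}

\subsection{Conclusion}

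\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Since $\HH(n)=0$, Lemma~\ref{lem:H} gives $|\HH(t)|\lesssim q^{-1}t^{-2q}$.
With Lemma~\ref{lem:param}, we obtain on $[t_*,n]$
\[
\NN(\e)^2\leq C_1\Big(\frac1q+\frac1t\Big)t^{-2q},\qquad|a|\leq C_1t^{2-q},
\]
where $C_1$ depends neither on $q$ nor on $n$.
We fix $q\geq\max(12,8C_1)$, and then $T_0\geq8C_1$ large enough for all the previous estimates to hold.
Both bounds in~\eqref{BS} are then improved by a factor $2$.
As~\eqref{BS} controls $\|u_n\|_{H^1}$, a continuity argument shows that $u_n$ is defined and satisfies~\eqref{BS} on $[T_0,n]$.
The proposition follows from~\eqref{small}, after increasing $T_0$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the weak continuity of the flow (see~\cite{MM} and~\cite[Lemma~2.10]{CM1}), in the following form.
If solutions $u_n$ of~\eqref{kdv} are uniformly bounded in $\C([T_0,T],H^1)$ and $u_n(T_0)\rightharpoonup u_0$ in $H^1$,
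then the solution $u$ with $u(T_0)=u_0$ is defined on $[T_0,T]$, and $u_n(t)\rightharpoonup u(t)$ in $H^1$ for all $t\in[T_0,T]$.

By Proposition~\ref{prop:uniform}, a subsequence of $(u_n(T_0))$ converges weakly in $H^1$, and the above result applies for every $T>T_0$.
We obtain a solution $u$ on $[T_0,+\infty)$ such that $\|u(t)-\V(t)\|_{H^1}\leq t^{5-q}$.
The scaling~\eqref{scaling} with $\rho=\xi$ maps $W_{1,\gamma}$ to $W_{\xi,\gamma}$.
Hence~\eqref{main} follows from~\eqref{VW} and Lemma~\ref{lem:rad}.

The terms subtracted from $u$ in~\eqref{main} separate in space as $t\to+\infty$. Moreover, since $\kappa^2/2=\sqrt{6/5}$,
\[
\|W_{\xi,\gamma}(t)\|^2\to\sqrt{\tfrac65}\,\|Q\|^2,\qquad\|\pa_xW_{\xi,\gamma}(t)\|^2\to\sqrt{\tfrac65}\,\xi^2\|Q\|^2.
\]
The $L^6$ norms of $W_{\xi,\gamma}(t)$ and $e^{-t\pa_x^3}u_+$ tend to zero, and $E(R_j)=0$.
Letting $t\to+\infty$ in the conservation laws gives the values of the mass and of the energy.
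\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\W=\sum_{k=1}^KW_{\xi_k,\gamma_k}$ and $m_K=\sqrt{6/5}\,K\|Q\|^2$.
By the previous proof, both $\|\W(t)\|^2$ and $\la u(t),\W(t)\ra$ tend to $m_K$.
Let $E_n$ be the set of frequencies within distance $t_n^{-\frac16}$ of $\{\pm\xi_1,\ldots,\pm\xi_K\}$.
Since the width of the bubbles is $\ell t_n^{\frac13}$, we have $\|\widehat\W(t_n)\|_{L^2(\R\setminus E_n)}\to0$.

The measure of $E_n$ with respect to $d\zeta/|\zeta|$ tends to zero, and $d\zeta/|\zeta|$ is invariant under dilations.
The finite measure $|\widehat\phi_l|^2d\zeta$ is absolutely continuous with respect to $d\zeta/|\zeta|$. Therefore
\[
\int_{E_n}|\widehat f_{l,n}|^2=\int_{\lambda_{l,n}E_n}|\widehat\phi_l|^2\longrightarrow0.
\]
It follows that $\la f_{l,n},\W(t_n)\ra\to0$ for each $l$, and so
$\la u(t_n)-\sum_lf_{l,n},\W(t_n)\ra\to m_K$.
The Cauchy--Schwarz inequality gives the stated lower bound.
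Finally, each soliton term in~\eqref{SRC} is of the form $f_{l,n}$ with $\phi_l=Q$,
and the linear wave is of this form with $\phi_l=u_+$ and $\lambda_{l,n}=1$.
\end{proof}

\end{document}
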